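\documentclass[11pt]{article}

\usepackage{amsfonts,amsmath,amssymb}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Lemma}{Lemma}[section]
\newtheorem{Remark}{Remark}[section]

\newcommand{\E}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Var}{{\rm Var}}
\newcommand{\OPT}{{\rm OPT}}
\newcommand{\LP}{{\rm LP}}

\allowdisplaybreaks

\begin{document}

\title{Division into Bins and a $1.26$-Approximation for\\ Weighted Completion Time on Unrelated Machines}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
This paper gives a deterministic polynomial-time $1.26$-approximation algorithm for minimizing the total weighted completion time on unrelated machines. The best ratio known previously was $1.3168+\varepsilon$. The main tool is a rounding theorem for fractional assignments. Each machine may order the jobs in its own way, and the theorem bounds the variance of the total weight of every prefix of every order at once. The bound is exact when the weights are equal. It is proved by dividing the fractional mass into bins and moving mass until each bin has at most one fractional coordinate, an idea similar to one in the sharp restricted isometry analysis of Cai and Zhang. The algorithm rounds a linear program of polynomial size, and its analysis can be checked by hand. As a consequence, the integrality gap of the configuration LP is at most $1.26$.
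\end{abstract}

\section{Introduction}

Minimizing the total weighted completion time is one of the basic problems of scheduling theory. On one machine it is solved by the rule of Smith \cite{Smith}. On unrelated machines it is APX-hard \cite{HSW}, and its approximability is a long-standing open problem. See, e.g., Schuurman and Woeginger \cite[Open Problem 8]{SW} and Kalaitzis, Svensson and Tarnawski \cite{KST}.

More precisely, in the problem $R\,||\sum_j w_jC_j$ there are $m$ machines and $n$ jobs. Job $j$ has a weight $w_j$ and needs time $p_{ij}$, possibly infinite, on machine $i$. Each job is to be processed without interruption on one machine, and each machine processes one job at a time. The goal is to minimize
\begin{equation}\label{eq:objective}
\sum_{j=1}^n w_jC_j,
\end{equation}
where $C_j$ is the completion time of job $j$. We write $\OPT$ for the minimum.

The usual approach is to solve a convex relaxation and round the resulting fractional assignment. Rounding the jobs independently gives the ratio $3/2$, as shown by Skutella \cite{Skutella} and by Sethuraman and Squillante \cite{SS}. Dependent rounding has led to a series of improvements. These include $3/2-10^{-7}$ in Bansal, Srinivasan and Svensson \cite{BSS}, $3/2-1/6000$ in Li \cite{Li20}, $1.488$ in Im and Shadloo \cite{IS}, $1.45$ in Im and Li \cite{IL}, $1.4$ in Harris \cite{Harris} (refined in \cite{HLRV}), and $1.36+\varepsilon$ in Li \cite{Li25}. Recently Tong and Xu \cite{TX} obtained $1.3168+\varepsilon$ by a finer analysis within Li's framework. The last two results round the configuration LP and have computer-assisted proofs. In the special case where all jobs on a machine have the same ratio $p_{ij}/w_j$, the ratio $(1+\sqrt2)/2+\varepsilon\approx1.207$ was obtained in \cite{KST}.

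The main result of this paper is a deterministic polynomial-time algorithm that finds, for every instance, a schedule with
\begin{equation}\label{eq:main}
\sum_{j=1}^n w_jC_j\le 1.26\cdot\OPT .
\end{equation}
This removes more than half of the distance between the best general ratio and the ratio known for the special case. It does not determine the approximability threshold, which remains open.

The method has a parallel in compressed sensing. Cai and Zhang \cite[Lemmas 3.1 and 5.2]{CZ} had to estimate a quadratic form at a dense vector from its values at sparse vectors. They divide the tail of the vector into bins of a common capacity. They then apply mean-preserving transfers of mass until each bin is carried by a single coordinate, and they follow the quadratic form through each transfer by an exact identity. We face the reverse task. The objective \eqref{eq:objective} is a nonnegative combination of squared prefix sums and linear terms, and we must pass from a dense fractional assignment to an integral one. The new difficulty is that a job links bins on different machines, so the bins cannot be treated one at a time or in an order of our choice. We overcome this by letting the process itself create and remove the walls between the bins.

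The closest earlier work is that of Li \cite{Li25}. From it we take the use of the machine-independent weights as sizes, the randomly shifted geometric classes, and transfers that preserve weight along cycles and paths. Li's rounding forms one group for each machine and class, at the beginning of the order, and gains over independent rounding only in that group. Our rounding gains in every bin along the order, and it allows jobs smaller than a bin. Tong and Xu \cite{TX} average over the shifts to reduce their analysis to a one-dimensional certificate, and our last step follows the same plan. Mean-preserving transfers also underlie pivotal sampling \cite{DT} and dependent rounding \cite{GKPS}; see \cite{AS} for the deterministic counterpart.

Section \ref{notation.sec} introduces the notation and the linear relaxation. Section \ref{main.sec} states the Bin Lemma, the rounding theorem and the scheduling result. Section \ref{gap.sec} considers integrality gaps. All proofs are in Section \ref{proofs.sec}.

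\section{Notations and Preliminaries}
\label{notation.sec}

All finite data are rational, and $z_+=\max(z,0)$. A job with $p_{ij}=0$ can be placed first on machine $i$, and a job of weight zero can be placed last on some machine, at no cost. We therefore assume $w_j>0$ and $p_{ij}>0$. Let $J_i=\{j:p_{ij}<\infty\}$, and assume that every job lies in some $J_i$. A \emph{fractional assignment} is a nonnegative vector $x=(x_{ij})_{j\in J_i}$ with $\sum_ix_{ij}=1$ for all $j$. It is an \emph{assignment} if its entries are $0$ or $1$.

Suppose each $J_i$ is linearly ordered. A \emph{prefix} is an initial segment $P$ of some $J_i$, possibly empty. The machine $i$ is regarded as part of the data of $P$. Define
\[
L_P(x)=\sum_{j\in P}w_jx_{ij},\qquad Q_P(x)=\sum_{j\in P}w_j^2x_{ij}.
\]

For the scheduling problem, order $J_i$ by non-increasing $r_{ij}=p_{ij}/w_j$. By Smith's rule \cite{Smith}, it is optimal to process the set $S$ of jobs assigned to $i$ in the reverse of this order. The cost on machine $i$ is then $\sum_{j\in S}r_{ij}w_j\sum_{l\in S,\,l\preceq j}w_l$. For a nonempty prefix $P$ with last job $j$, put $\gamma_P=r_{ij}-r_{ij'}\ge0$ if $j$ has a successor $j'$, and $\gamma_P=r_{ij}$ otherwise. Put $\gamma_P=0$ if $P$ is empty. Then $r_{ij}$ is the sum of $\gamma_P$ over the prefixes of $J_i$ that contain $j$. Hence an assignment $X$ has cost $H(X)/2$, where
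\begin{equation}\label{eq:H}
H(x)=\sum_P\gamma_P\left(L_P(x)^2+Q_P(x)\right)
\end{equation}
and the sum runs over the prefixes of all machines. This decomposition is standard; see \cite{BSS,Li25}.

For $\tau\ge0$, define the affine function
\[
F_{P,\tau}(x)=2\tau L_P(x)-\tau^2+\sum_{j\in P}(w_j-\tau)_+^2\,x_{ij}.
\]
Let $w_{\min}=\min_jw_j$ and $W=\sum_jw_j$. Let $\mathcal T$ consist of $0$ and of the numbers $1.01^kw_{\min}$, $k=0,1,\dots$, that do not exceed $W$. Our relaxation is the following linear program of polynomial size, in which $x$ ranges over the fractional assignments:
\begin{equation}\label{eq:LP}
\LP=\min_{x,f}\Big\{\frac12\sum_P\gamma_P\big(f_P+Q_P(x)\big):\ f_P\ge F_{P,\tau}(x)\ \mbox{ for all $P$ and all }\tau\in\mathcal T\Big\}.
\end{equation}
Lower bounds that treat large and small jobs differently are familiar from the analysis of the configuration LP \cite{KST,Li25,TX}. Here such bounds are imposed directly as constraints.

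\begin{Lemma}\label{lm:LP}
For every assignment $X$, prefix $P$ and $\tau\ge0$, we have $F_{P,\tau}(X)\le L_P(X)^2$. In particular, $\LP\le\OPT$. Moreover, every feasible solution $(x,f)$ of \eqref{eq:LP} satisfies
\begin{equation}\label{eq:grid}
f_P\ge F_{P,\tau}(x)-10^{-4}L_P(x)^2\qquad\mbox{for all $P$ and all }\tau\ge0.
\end{equation}
\end{Lemma}

Finally, for $b>0$ let $\psi_b$ be the function on $\mathbb R$ of period $b$ with
\[
\psi_b(u)=u(b-u),\qquad 0\le u\le b.
\]
It is even, and $0\le\psi_b\le b^2/4$. The function $u^2+\psi_b(u)$ is affine on each interval $[kb,(k+1)b]$, $k\in\Z$.

\section{Rounding of Prefix Sums and Weighted Completion Time}
\label{main.sec}

We first state an elementary inequality for a single bin. It leads to the rounding theorem in Section \ref{rounding.sec}, which is applied to scheduling in Section \ref{scheduling.sec}.

\subsection{Bin Lemma}
\label{bin.sec}

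Suppose a job of weight $w$ has mass $y\in[0,w]$ on a machine. Rounding this mass to $0$ or $w$ without bias has variance $y(w-y)$. The following lemma bounds this variance, in a bin with only one fractional job left, by a linear function of the masses. Linear functions keep their expectations during the rounding.

\begin{Lemma}[Bin Lemma]\label{lm:bin}
Let $b>0$ and $0\le y_j\le w_j$ for $j$ in a finite set $B$. Suppose $\sum_{j\in B}y_j\in b\Z$, and $y_j\in\{0,w_j\}$ for all but at most one $j\in B$. Then
\begin{equation}\label{eq:bin}
\sum_{j\in B}y_j(w_j-y_j)\le\sum_{j\in B}y_j\,|w_j-b|.
\end{equation}
\end{Lemma}

\subsection{Rounding of prefix sums}
\label{rounding.sec}

In this subsection the orders on the sets $J_i$ are arbitrary and need not be related to each other. For $b>0$ define
\begin{equation}\label{eq:V}
V_P(x,b)=\psi_b\big(L_P(x)\big)+\sum_{j\in P}w_jx_{ij}\,|w_j-b|.
\end{equation}

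\begin{Theorem}\label{th:rounding}
Let $x$ be a fractional assignment and let $b>0$.
\begin{enumerate}
\item[(i)] There is a random assignment $X$ with $\E X=x$ such that
\begin{equation}\label{eq:var}
\Var\big(L_P(X)\big)\le V_P(x,b)\qquad\mbox{for every prefix $P$.}
\end{equation}
\item[(ii)] Let $\mu_P\ge0$ be given for each prefix, and let $g$ be an affine function. For rational data, one can find deterministically in polynomial time an assignment $X$ such that
\[
\sum_P\mu_PL_P(X)^2+g(X)\le\sum_P\mu_P\big(L_P(x)^2+V_P(x,b)\big)+g(x).
\]
\end{enumerate}
\end{Theorem}

\begin{Remark}{\rm
The bound \eqref{eq:var} is attained in several situations. If all weights equal $b$, then $L_P(X)\in b\Z$, so every unbiased rounding has variance at least $\psi_b(L_P(x))=V_P(x,b)$. In this case part (i) also follows from the bucket construction of Shmoys and Tardos \cite{ST}. For unequal weights, let $P$ consist of a job of weight $w<b$ with mass $w$ and a job of weight $w'>b$ with mass $b-w$. Every unbiased rounding has variance $(b-w)(w'-b+w)$, which again equals $V_P(x,b)$.
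}\end{Remark}

\begin{Remark}{\rm
Suppose all weights are at least $b$, and write $L_P(x)=kb+r$ with $k\in\Z$ and $0\le r<b$. Then
\[
V_P(x,b)=Q_P(x)-(kb^2+r^2).
\]
Independent rounding gives the bound $Q_P(x)$. The gain in \cite{Li25} is $\min(L_P(x),b)^2$, which is the contribution of the first bin.
}\end{Remark}

\subsection{Weighted completion time}
\label{scheduling.sec}

Theorem \ref{th:rounding} is useful when the weights are comparable with $b$, so we apply it to one class of weights at a time. Let $\beta=8/7$. The algorithm is as follows.
\begin{enumerate}
\item Compute an optimal solution $(x,f)$ of \eqref{eq:LP}.
\item For a shift $z\in[1,3)$ and $k\in\Z$, put
\begin{equation}\label{eq:classes}
a_k=3^kz,\qquad K_k=\{j:a_k\le w_j<3a_k\},\qquad b_k=3^k\,10^{-4}\lfloor10^4\beta z\rfloor .
\end{equation}
Starting from $x$, round the nonempty classes one after another. To round $K_k$, hold all other variables fixed and apply Theorem \ref{th:rounding}(ii) to the function $H$ with $b=b_k$.
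\item Return the cheapest of the assignments obtained from the different shifts.
\end{enumerate}
The number $b_k$ is a rational approximation of $\beta a_k$. It is chosen so that only $O(n)$ shifts need to be tried.

\begin{Theorem}\label{th:main}
The algorithm is deterministic and runs in polynomial time. For every instance of $R\,||\sum_jw_jC_j$ it returns a schedule of cost at most $1.26\cdot\LP\le1.26\cdot\OPT$.
\end{Theorem}

\begin{Remark}{\rm
As in \cite{Li25,TX}, we use that the weights do not depend on the machine, which is part of the standard definition of the problem. The algorithms in \cite{BSS,IS,IL,Harris} also allow weights $w_{ij}$. Theorem \ref{th:main} makes no claim about that extension.
}\end{Remark}

\section{Integrality Gaps}
\label{gap.sec}

A solution of the configuration LP \cite{SvW} consists of a probability distribution on the subsets of $J_i$ for each machine $i$, such that the marginals form a fractional assignment. Its value is the sum of the expected costs on the machines. The integrality gap of a relaxation is the supremum, over all instances, of $\OPT$ divided by the optimal value of the relaxation.

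\begin{Theorem}\label{th:gap}
The integrality gap of the configuration LP for $R\,||\sum_jw_jC_j$ is at most $1.26$. The integrality gap of \eqref{eq:LP} lies between $(1+\sqrt2)/2$ and $1.26$.
\end{Theorem}

The lower bound uses the mixture of large and very small jobs that goes back to Kawaguchi and Kyan \cite{KK}. It shows that no analysis against \eqref{eq:LP} can lower the ratio in Theorem \ref{th:main} by more than $0.053$. We do not know whether $(1+\sqrt2)/2$ can be reached. For the configuration LP, a lower bound of $1.08$ on the gap is given in \cite{KST}.

\section{Proofs}
\label{proofs.sec}

We prove the three theorems first. Lemmas \ref{lm:LP} and \ref{lm:bin}, and a one-variable estimate needed for Theorem \ref{th:main}, are proved in Section \ref{lemmas.sec}.

\subsection{Proof of Theorem \ref{th:rounding}}

We work with the masses $y_{ij}=w_jx_{ij}$, which will change during the procedure. They always satisfy $0\le y_{ij}\le w_j$ and $\sum_iy_{ij}=w_j$. Call a pair $(i,j)$ \emph{fractional} if $0<y_{ij}<w_j$. For a vector $v=(v_{ij})$ and a prefix $P$ of machine $i$, write $v(P)=\sum_{j\in P}v_{ij}$.

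\medskip\noindent\textbf{The procedure.}
Each prefix is \emph{free}, \emph{pinned} or \emph{released}, and it can change its state only in this order. Initially the empty prefixes are pinned and all others are free. If $P'\subset P$ are consecutive among the pinned prefixes of a machine, we call $P\setminus P'$ a \emph{closed bin}. The jobs that follow the largest pinned prefix form the \emph{open bin} of the machine. Thus the bins of machine $i$ partition $J_i$. Repeat the following steps.
\begin{enumerate}
\item Pin every free prefix $P$ with $y(P)\in b\Z$.
\item As long as some closed bin $P\setminus P'$ contains at most one fractional pair, release $P$. This merges the bin with the next one.
\item If no pair is fractional, stop and output $X_{ij}=y_{ij}/w_j$. Otherwise perform one transfer, as described next.
\end{enumerate}

Form the bipartite graph whose vertices are the jobs and the bins. Each fractional pair $(i,j)$ is an edge, joining $j$ to the bin of machine $i$ that contains $j$. No job has degree one, since $\sum_iy_{ij}=w_j$. Every closed bin has degree at least two, by Step 2. Hence the graph contains a simple cycle, or else it is a forest and contains a simple path between two leaves, both of which are open bins. Put the values $+1$ and $-1$ alternately on the edges of this cycle or path, and put $0$ on all other pairs. The resulting vector $d\ne0$ has the following properties.
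\begin{itemize}
\item For every job $j$, $\sum_id_{ij}=0$.
\item In every bin, $d$ has at most one entry $+1$ and at most one entry $-1$.
\item In every closed bin, the entries of $d$ sum to zero.
\end{itemize}
In particular, $d(A)=0$ for every pinned prefix $A$. Now let $P$ be any prefix, and let $A^*$ be the largest pinned prefix contained in it. The set $P\setminus A^*$ lies in one bin, and $d(P)=\sum_{j\in P\setminus A^*}d_{ij}\in\{0,\pm1\}$. Therefore
\begin{equation}\label{eq:straddle}
d(P)^2\le\sum_{j\in P\setminus A}d_{ij}^2\qquad\mbox{for every pinned prefix }A\subseteq P.
\end{equation}

After Step 1, the mass of each free prefix lies in the interior of an interval $[kb,(k+1)b]$. Let $[-t_-,t_+]$ be the set of all $t$ for which $0\le y_{ij}+td_{ij}\le w_j$ for all pairs and the mass of each free prefix under $y+td$ stays in its interval. Both $t_-$ and $t_+$ are positive and finite. A \emph{transfer} replaces $y$ by $y+t_+d$ or by $y-t_-d$. The rule for choosing between the two is given below.

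A transfer does not change the mass of a pinned prefix, so this mass always belongs to $b\Z$. Each transfer either makes a fractional pair non-fractional, after which it never changes, or causes a free prefix to be pinned in the next round. The procedure therefore stops after at most $2mn$ transfers.

\medskip\noindent\textbf{The potential.}
Fix a prefix $P$ of machine $i$. We attach to it a prefix $A\subseteq P$, called its \emph{anchor}. Initially $A=P$. Whenever $A$ is released because of a closed bin $A\setminus A'$, the anchor becomes $A'$. At any time, either $A$ is pinned, or $A=P$ and $P$ is free. Define
\begin{equation}\label{eq:Phi}
\Phi_P=y(P)^2+\psi_b\big(y(A)\big)+\sum_{j\in A}y_{ij}|w_j-b|+\sum_{j\in P\setminus A}y_{ij}(w_j-y_{ij}).
\end{equation}
At the start $\Phi_P=L_P(x)^2+V_P(x,b)$. All terms are nonnegative, so at the end $\Phi_P\ge L_P(X)^2$.

Step 1 does not change $\Phi_P$. Step 2 changes it only when the anchor moves from $A$ to $A'$. In that case $y(A)$ and $y(A')$ are in $b\Z$, so the term with $\psi_b$ vanishes before and after. The change in $\Phi_P$ is
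\[
\sum_{j\in A\setminus A'}\Big(y_{ij}(w_j-y_{ij})-y_{ij}|w_j-b|\Big),
\]
which is at most zero by Lemma \ref{lm:bin}.

Now consider $\Phi_P$ along the segment $y+td$, $-t_-\le t\le t_+$, of a transfer. If $A=P$ is free, then $\Phi_P$ is affine in $t$, because $u^2+\psi_b(u)$ is affine on each interval $[kb,(k+1)b]$. If $A$ is pinned, the term with $\psi_b$ stays zero. Then $\Phi_P$ is a polynomial of degree at most two in $t$, and the coefficient of $t^2$ is
\[
d(P)^2-\sum_{j\in P\setminus A}d_{ij}^2\le0
\]
by \eqref{eq:straddle}. In both cases $\Phi_P$ is a concave polynomial of degree at most two on the segment.

\medskip\noindent\textbf{The choice of the transfer.}
Every polynomial $q(t)=q_0+q_1t+q_2t^2$ satisfies the weighted parallelogram identity
\begin{equation}\label{eq:identity}
\frac{t_-}{t_-+t_+}\,q(t_+)+\frac{t_+}{t_-+t_+}\,q(-t_-)=q(0)+q_2\,t_-t_+.
\end{equation}
For part (i), choose the two endpoints with the probabilities that appear in \eqref{eq:identity}. Then $y$ is a martingale and every $\Phi_P$ is a supermartingale. The number of steps is bounded, so $\E X=x$ and $\E L_P(X)^2\le L_P(x)^2+V_P(x,b)$. This is \eqref{eq:var}.

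For part (ii), choose the endpoint at which $\sum_P\mu_P\Phi_P+g$ is smaller, where $g$ is evaluated at $(y_{ij}/w_j)$. By \eqref{eq:identity} this quantity never increases, which gives the required inequality. Let $D$ be a common denominator of $b$, the weights and the initial masses. By induction, all step lengths and all masses are integer multiples of $1/D$. Their encoding lengths are thus polynomially bounded, and the procedure runs in polynomial time. \quad$\square$

\subsection{Proof of Theorem \ref{th:main}}

The classes $K_k$ and the numbers $b_k$ in \eqref{eq:classes} are piecewise constant functions of $z\in[1,3)$. They can change only when $z=3^{-k}w_j$ for some $j$ and $k$, or when $10^4\beta z$ is an integer. There are $O(n)$ such points. It suffices to try $z=1$, these points, and the midpoint of each interval into which they cut $[1,3)$. Hence the algorithm runs in polynomial time.

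Fix $z$, and let $X^z$ be the assignment produced from it. As a function of the variables of class $K_k$, the function $H$ is the sum of $\sum_P\gamma_PL_{P\cap K_k}^2$ and an affine function. Each set $P\cap K_k$ is a prefix for the order induced on $J_i\cap K_k$, so Theorem \ref{th:rounding}(ii) applies. The variables of $K_k$ still have their values from $x$ when this class is rounded. Adding the increases of $H$ over the classes, we obtain
\begin{equation}\label{eq:Hz}
H(X^z)\le\sum_P\gamma_P\Big(L_P(x)^2+Q_P(x)+\sum_kV_{P\cap K_k}(x,b_k)\Big).
\end{equation}
Let $z=3^\theta$, with $\theta$ uniform on $[0,1)$, and let $\alpha=1.26$. We shall show that every prefix $P$ satisfies
\begin{equation}\label{eq:target}
L_P(x)^2+Q_P(x)+\E\sum_kV_{P\cap K_k}(x,b_k)\le\alpha\big(f_P+Q_P(x)\big).
\end{equation}
By \eqref{eq:Hz}, some shift then gives $H(X^z)/2\le\alpha\cdot\LP$. Together with Lemma \ref{lm:LP}, this proves the theorem.

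If $L_P(x)=0$, the left side of \eqref{eq:target} is zero and $f_P\ge F_{P,0}(x)=0$. Otherwise, measure the numbers $w_j$, $a_k$ and $b_k$ in units of $L_P(x)$, and $f_P$ in units of $L_P(x)^2$. Both \eqref{eq:grid} and \eqref{eq:target} are homogeneous, so we may assume
\[
L_P(x)=\sum_{j\in P}y_j=1,\qquad\mbox{where }y_j=w_jx_{ij}.
\]
Put $\ell=\ln3$ and $\eta=10^{-4}$. In any unit we have $(1-\eta)\beta a_k\le b_k\le\beta a_k$, and
\begin{equation}\label{eq:average}
\E\sum_{k\in\Z}h(a_k)=\frac1\ell\int_0^\infty h(a)\,\frac{da}{a}
\end{equation}
for every nonnegative measurable function $h$.

\medskip\noindent\textbf{A linear bound for one class.}
For $0\le t\le b$ and $u\ge0$,
\begin{equation}\label{eq:tangent}
\psi_b(u)\le(b-t)u+t^2/4.
\end{equation}
For $u\le b$ this is the inequality $(u-t/2)^2\ge0$. For $u\ge b$ the right side is at least $(b-t/2)^2\ge b^2/4$.

Let $T$ and $\lambda$ be given by Lemma \ref{lm:certificate} below, so that $0\le T(a)\le\min(\beta a,1)$. Apply \eqref{eq:tangent} with $b=b_k$, $t=(1-\eta)T(a_k)$ and $u=\sum_{j\in P\cap K_k}y_j$. Since $|w-b|=w-b+2(b-w)_+$, we get
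\begin{equation}\label{eq:oneclass}
V_{P\cap K_k}(x,b_k)\le\sum_{j\in P\cap K_k}y_j\Big(w_j-T(a_k)+\eta+2(\beta a_k-w_j)_+\Big)+\frac{T(a_k)^2}{4}.
\end{equation}

\medskip\noindent\textbf{Averaging over the shift.}
Job $j$ belongs to $K_k$ exactly when $w_j/3<a_k\le w_j$. Also,
\[
\int_{w/3}^w2(\beta a-w)_+\,\frac{da}{a}=\kappa w,\qquad\mbox{where }\kappa=2(\beta-1-\ln\beta).
\]
Sum \eqref{eq:oneclass} over $k$ and use \eqref{eq:average}. With $\tau=4/5$, Lemma \ref{lm:certificate} then gives
\begin{align*}
\E\sum_kV_{P\cap K_k}(x,b_k)
&\le\sum_{j\in P}y_j\left(w_j+\eta-\frac1\ell\Big(\int_{w_j/3}^{w_j}T(a)\frac{da}{a}-\kappa w_j\Big)\right)+\frac1{4\ell}\int_0^\infty T(a)^2\frac{da}{a}\\
&\le\sum_{j\in P}y_j\left((\alpha-1)w_j+\alpha\frac{(w_j-\tau)_+^2}{w_j}\right)+\eta+\lambda+\frac1{4\ell}\int_0^\infty T(a)^2\frac{da}{a}\\
&\le(\alpha-1)Q_P(x)+\alpha\big(F_{P,\tau}(x)-2\tau+\tau^2\big)+\eta+0.2093.
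\end{align*}
Here $\alpha(2\tau-\tau^2)=1.2096$, and $F_{P,\tau}(x)\le f_P+\eta$ by \eqref{eq:grid}. The left side of \eqref{eq:target} is therefore at most
\[
\alpha\big(f_P+Q_P(x)\big)+1.2093-1.2096+(1+\alpha)\eta .
\]
Since $(1+\alpha)\eta=0.000226<0.0003$, this proves \eqref{eq:target}. \quad$\square$

\subsection{Proof of Theorem \ref{th:gap}}

The upper bound for \eqref{eq:LP} is contained in Theorem \ref{th:main}. Consider a solution of the configuration LP. Let $x$ be its marginals, and let $f_P$ be the expectation of $L_P^2$ under the distribution on the machine of $P$. The first inequality of Lemma \ref{lm:LP} involves only the set of jobs on that machine, and its proof applies to any such set. Since $F_{P,\tau}$ is affine, $(x,f)$ is feasible for \eqref{eq:LP}. By \eqref{eq:H} it has the same value as the given solution. This proves the first statement.

For the lower bound, take $m$ machines and $\xi m$ large jobs, where $0<\xi<1$. A large job has weight $1$ and processing time $1$ on every machine. Each machine also has $N$ small jobs of weight and processing time $\sigma/N$, which cannot run on any other machine. All ratios $r_{ij}$ equal $1$, so only the prefixes $P=J_i$ contribute to \eqref{eq:H}. A machine that receives $k$ large jobs contributes at least $(k+\sigma)^2+k\ge\sigma^2+(2+2\sigma)k$. Thus
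\[
2\,\OPT/m\ge2\xi+2\xi\sigma+\sigma^2.
\]
Now spread each large job equally over the machines. For $P=J_i$ we have $Q_P(x)=\xi+\sigma^2/N$, and for all $\tau\ge0$,
\[
F_{P,\tau}(x)\le2\tau(\xi+\sigma)-\tau^2+\xi(1-\tau)^2+\frac{\sigma^2}{N}\le\xi+\frac{\sigma^2}{1-\xi}+\frac{\sigma^2}{N}.
\]
Hence $2\,\LP/m\le2\xi+\sigma^2/(1-\xi)+2\sigma^2/N$. Let $N\to\infty$, and let $\xi\to1-1/\sqrt2$ and $\sigma\to\sqrt2-1$ through rational values. The two bounds tend to $1$ and $2(\sqrt2-1)$, whose ratio is $(1+\sqrt2)/2$. \quad$\square$

\subsection{Technical Lemmas}
\label{lemmas.sec}

\noindent\textbf{Proof of Lemma \ref{lm:LP}.}
Let $S$ be the set of jobs of $P$ that $X$ assigns to the machine of $P$, and let $L=\sum_{j\in S}w_j$. The first claim is equivalent to $\sum_{j\in S}(w_j-\tau)_+^2\le(L-\tau)^2$. This is clear if no $j\in S$ has $w_j>\tau$. Otherwise it follows from $\sum_{j\in S}(w_j-\tau)_+\le L-\tau$. Taking an optimal assignment $X$ and $f_P=L_P(X)^2$ gives $\LP\le\OPT$.

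To prove \eqref{eq:grid}, write $L=L_P(x)$ and $F(\tau)=F_{P,\tau}(x)$. The function $F$ is continuously differentiable and tends to $-\infty$ as $\tau\to\infty$. On $[0,w_{\min}]$ it equals $Q_P(x)+(\sum_{j\in P}x_{ij}-1)\tau^2$, which is monotone. So $F$ has a maximizer $\tau^*$ in $\{0\}\cup[w_{\min},\infty)$. If $\tau^*=0$, then $f_P\ge F(\tau^*)$ and we are done. Otherwise
\[
0=F'(\tau^*)=2\Big(L-\tau^*-\sum_{j\in P}(w_j-\tau^*)_+\,x_{ij}\Big),
\]
so $\tau^*\le L\le W$. There is then $\tau'\in\mathcal T$ with $0\le\tau^*-\tau'\le L/100$. Since $F(\tau)+\tau^2$ is convex and $F'(\tau^*)=0$,
\[
f_P\ge F(\tau')\ge F(\tau^*)-(\tau^*-\tau')^2\ge F(\tau^*)-10^{-4}L^2. \quad\square
\]

\medskip\noindent\textbf{Proof of Lemma \ref{lm:bin}.}
We use two properties of $\psi=\psi_b$. First, $\psi(u+v)\le\psi(u)+\psi(v)$. By periodicity it is enough to consider $u,v\in[0,b]$. If $u+v\le b$, the right side exceeds the left by $2uv$. If $u+v>b$, replace $(u,v)$ by $(b-u,b-v)$, which changes neither side. Second,
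\begin{equation}\label{eq:psi}
u(b-u)\le\psi(u)\le u\,|u-b|,\qquad u\ge0.
\end{equation}
Both inequalities are equalities for $u\le b$. For $u>b$ the first is clear, and $\psi(u)=\psi(u-b)\le b(u-b)\le u(u-b)$.

If every $y_j$ is in $\{0,w_j\}$, the left side of \eqref{eq:bin} is zero. Otherwise let $l$ be the exceptional index. The function $\psi$ is even and has period $b$, and $\sum_{j\in B}y_j\in b\Z$. Therefore
\[
y_l(b-y_l)\le\psi(y_l)=\psi\Big(\sum_{j\ne l}y_j\Big)\le\sum_{j\ne l}\psi(y_j)\le\sum_{j\ne l}y_j\,|w_j-b|.
\]
The last step uses \eqref{eq:psi} and $y_j\in\{0,w_j\}$. Adding $y_l(w_l-b)\le y_l|w_l-b|$ gives \eqref{eq:bin}. \quad$\square$

\medskip
The last lemma supplies the function $T$ used in \eqref{eq:oneclass}.

\begin{Lemma}\label{lm:certificate}
Let $\alpha=1.26$, $\beta=8/7$, $\tau=4/5$, $\ell=\ln3$ and $\kappa=2(\beta-1-\ln\beta)$. There are a number $\lambda$ and a piecewise continuous function $T$ on $(0,\infty)$ with $0\le T(a)\le\min(\beta a,1)$ such that
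\begin{equation}\label{eq:cert1}
\frac1\ell\Big(\int_{w/3}^wT(a)\frac{da}{a}-\kappa w\Big)\ge(2-\alpha)w-\alpha\frac{(w-\tau)_+^2}{w}-\lambda\qquad\mbox{for all }w>0,
\end{equation}
and
\begin{equation}\label{eq:cert2}
\lambda+\frac1{4\ell}\int_0^\infty T(a)^2\frac{da}{a}<0.2093.
\end{equation}
\end{Lemma}

\noindent\textbf{Proof of Lemma \ref{lm:certificate}.}
We have $\ell=1.098612\ldots$ and $\kappa=0.018651\ldots$. Define
\begin{align*}
c_1&=\ell\alpha\tau^2=0.88592\ldots, & c_2&=2\ell(\alpha-1)-\kappa-\beta/3=0.171674\ldots,\\
c_3&=\sqrt{c_1(\beta+c_2)}=1.07915\ldots, & a_*&=\sqrt{c_1/(\beta+c_2)}=0.8209\ldots,
\end{align*}
and $\lambda=2\alpha\tau-2c_3/\ell=0.05142\ldots$. Let
\[
T(a)=\begin{cases}
a, & 0<a<1/4,\\
\beta a, & 1/4\le a\le a_*,\\
(c_1/a-c_2a)_+, & a>a_*.
\end{cases}
\]
This function is continuous at $a_*$ and non-increasing after $a_*$. Since $\beta a_*<0.94$, it satisfies $0\le T(a)\le\min(\beta a,1)$.

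Let $\Delta(w)$ be $\ell$ times the difference between the left and right sides of \eqref{eq:cert1}. For $w\ge\tau$, the definitions of $c_1$, $c_2$ and $\lambda$ give
\begin{equation}\label{eq:Delta}
\Delta(w)=\int_{w/3}^wT(a)\frac{da}{a}+\Big(c_2+\frac\beta3\Big)w+\frac{c_1}{w}-2c_3.
\end{equation}
We show that $\Delta\ge0$ in three ranges.
\begin{enumerate}
\item Let $0<w\le\tau$. Write $e(w)$ for the length of $[w/3,w]\cap[0,1/4]$. Then
\[
\Delta(w)=\ell\lambda-\Big(\ell(2-\alpha)+\kappa-\frac{2\beta}3\Big)w-\frac{e(w)}7\ \ge\ 0.0564-0.07\,w-\frac{e(w)}7.
\]
The last expression is affine between consecutive points of $0,\frac14,\frac34,\frac45$. At these points $e$ equals $0,\frac16,0,0$, and the expression is positive at each of them.

\item Let $\tau\le w\le a_*$. Here $w/3>1/4$, so the integral in \eqref{eq:Delta} equals $2\beta w/3$. By the inequality of arithmetic and geometric means,
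\[
\Delta(w)=(\beta+c_2)w+c_1/w-2c_3\ge0.
\]

\item Let $w>a_*$. Since $T(w)\ge c_1/w-c_2w$ and $T(w/3)\le\beta w/3$, differentiating \eqref{eq:Delta} gives
\[
w\Delta'(w)=T(w)-T(w/3)+\Big(c_2+\frac\beta3\Big)w-\frac{c_1}{w}\ge0.
\]
Hence $\Delta(w)\ge\Delta(a_*)\ge0$.
\end{enumerate}
This proves \eqref{eq:cert1}.

It remains to compute the integral in \eqref{eq:cert2}. The function $T$ vanishes beyond $\sqrt{c_1/c_2}$. Using $c_1=(\beta+c_2)a_*^2$, we find
\begin{align*}
\int_0^\infty T(a)^2\frac{da}{a}
&=\frac{\beta^2a_*^2}{2}-\frac{\beta^2-1}{32}+\frac{c_1^2}{2a_*^2}-\frac{c_2^2a_*^2}{2}-c_1c_2\ln\frac{c_1}{c_2a_*^2}\\
&=c_1\Big(\beta-c_2\ln\big(1+\beta/c_2\big)\Big)-\frac{15}{1568}.
\end{align*}
Here $\ln(1+\beta/c_2)=2.03563\ldots$, so the integral equals $0.69331\ldots$. Dividing by $4\ell$ gives a number less than $0.15778$. Since $\lambda<0.05143$, the left side of \eqref{eq:cert2} is less than $0.20921$. \quad$\square$

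\end{document}
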